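# Deterministic polynomial-time factorization of sparse polynomials of bounded individual degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that completely factors sparse polynomials of bounded individual degree, over ℚ and over finite fields of any fixed characteristic. It outputs circuits for exactly the irreducible factors, with their multiplicities. The best previous algorithms either take quasi-polynomial time or return spurious factors that they cannot detect. We also prove the factor sparsity conjecture for integer polynomials with polynomially bounded coefficients. The method is the decoupling of variables that Antoulas, Gosea and Poussot-Vassal introduced for multivariate rational interpolation.

## 1. Introduction

Let $\mathcal S(n,s,d)$ be the set of nonzero polynomials in $x_1,\dots,x_n$ with at most $s$ terms and degree at most $d$ in each variable. We assume $n,s\ge2$ and $d\ge 1$. Randomized factorization of sparse polynomials goes back to von zur Gathen and Kaltofen [GK]. It has been open whether, for fixed $d$, members of $\mathcal S(n,s,d)$ can be factored deterministically in time $\mathrm{poly}(n,s)$.

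### Previous results

- Polynomial time was achieved for $d=1$ by Shpilka and Volkovich [SV] and for $d=2$ by Volkovich [Vol].
- Bhargava, Saraf and Volkovich [BSV] achieved time $s^{O(d^7\log n)}$. They proved that factors have at most $s^{O(d^2\log n)}$ terms. The *factor sparsity conjecture* asserts the bound $s^{\mathrm{poly}(d)}$. Bisht and Saxena [BS] proved it for symmetric polynomials.
- Chuyoon and Shpilka [CS1] improved the time to $\mathrm{poly}(n,s^{d^2\log n})$, the best previous bound for complete factorization. They also find the $s$-sparse divisors in polynomial time.
- Bhattacharjee, Kothary, Rai and Saraf [BKRS] output in polynomial time a list of circuits that includes all irreducible factors, in characteristic $0$ or greater than $d$. The list may contain non-factors, and they leave open how to detect them.
- Dutta, Sinhababu and Thierauf [DST] asked for a polynomial-time algorithm to factor a black-box product of irreducible members of $\mathcal S(n,s,d)$. Chuyoon and Shpilka [CS2] gave one in zero or sufficiently large characteristic.

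For general fixed $d$, none of these results decides even irreducibility in polynomial time.

### New results

Let $K$ be $\mathbb Q$ or a finite field $\mathbb F_q$ of characteristic $p$. Running times suppress a polynomial in the coefficient bit length over $\mathbb Q$, and in $p$ and $\log q$ over $\mathbb F_q$, as in deterministic univariate factoring. Factors are computed up to nonzero scalars. Over $\mathbb F_q$, constants and query points may lie in extensions of polynomially bounded degree.

We write $c(d)$ for a computable function of $d$ alone. **Over $\mathbb Q$, $c(d)=O(d^2)$.**

**Theorem 1.** Given $f\in\mathcal S(n,s,d)$ over $K$, a deterministic algorithm computes in time $\mathrm{poly}(n,s^{c(d)})$ arithmetic circuits for exactly the distinct irreducible factors of $f$, with their multiplicities. In particular, it decides irreducibility. If an irreducible factor has $T$ terms, these can be listed in time $\mathrm{poly}(n,(sT)^{c(d)})$, without knowing $T$ in advance.

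**Theorem 2.** Let $F\ne0$ have total degree at most $D$, and suppose each irreducible factor of $F$ divides some member of $\mathcal S(n,s,d)$. From a black box for $F$, one can deterministically compute the multiplicities of its distinct irreducible factors and an evaluation procedure for each. The construction and each evaluation take time $\mathrm{poly}(n,D,s^{c(d)})$.

The factors in Theorem 2 need not be sparse. When they are, sparse interpolation recovers them. This answers the question of [DST] over finite fields of small characteristic as well.

Write $\|\cdot\|_2$ for the Euclidean norm of the coefficient vector.

**Theorem 3.** Let $f\neq0$ have at most $s$ terms and arbitrary degree. Suppose its coefficients are algebraic integers all of whose conjugates have modulus at most $H$. Then every divisor $g\in\mathbb C[x_1,\dots,x_n]$ of individual degree at most $d$ has at most
$$s^{2d+1}H^2$$
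terms. If moreover $g\mid f$ in $\mathbb Z[x_1,\dots,x_n]$, then $\|g\|_2\le s^d\|f\|_2$.

Thus the sparsity conjecture holds for coefficients $\pm1$, for roots of unity, and for integers of modulus $s^{\mathrm{poly}(d)}$. The classical norm bound has $2^{nd}$ in place of $s^d$ [Mah]. The dimension-free coefficient bound of Huang and Gao [HG] is exponential in the number of terms of $g$.

**Corollary 4.** If $f\in\mathcal S(n,s,d)$ has integer coefficients of modulus at most $H$, all its irreducible factors over $\mathbb Q$ can be written out term by term in deterministic time $\mathrm{poly}(n,s^{d^2},H)$.

We do not prove the sparsity conjecture for arbitrary coefficients. Theorems 1 and 2 do not depend on it.

### The idea

Antoulas, Gosea and Poussot-Vassal [AGP] show that the barycentric weights of an $n$-variate rational function are products of solutions of univariate problems, each normalized at a reference node. Up to known factors, these weights are values of the denominator $g$. Their decoupling is therefore the identity

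$$\frac{g(b)}{g(a)}=\prod_{i=1}^n\frac{g(b_1,\dots,b_{i-1},b_i,a_{i+1},\dots,a_n)}{g(b_1,\dots,b_{i-1},a_i,a_{i+1},\dots,a_n)}.\tag{1}$$

Each ratio needs $g$ only on an axis-parallel line, and only *up to a scalar*.

We apply this to an unknown factor $g$. The usual route, through Hilbert's irreducibility theorem, restricts to a generic plane, where the degree can be as large as $nd$. Axis-parallel restrictions keep the degree bounded, so their degeneracy conditions are sparse polynomials.

The main step is to show that irreducibility itself decouples: it is determined by the coordinate planes through one point (Theorem 8). No single plane need suffice. For example, $\prod_{\pm}(x_1\pm\sqrt{x_2}\pm\sqrt{x_3}\pm\sqrt{x_4})$ is irreducible over $\mathbb C$, but all its coordinate-plane sections are reducible.

## 2. Lines and planes through a point

In Sections 2–4, $K$ is any perfect field and $k$ is its algebraic closure. Let $F\in K[x_1,\dots,x_n]$ be nonzero, with distinct irreducible factors $g_1,\dots,g_m$. Fix $a\in K^n$. Write $\varphi|_i$ and $\varphi|_{ij}$ for the restrictions of a polynomial $\varphi$ to the $x_i$-line and the $(x_i,x_j)$-plane through $a$.

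Let $r_i(F)$ be the number of distinct roots of $F$, as a polynomial in $x_i$, over the algebraic closure of $k(x_l:l\ne i)$. Call $a$ **transversal** for $F$ if $F(a)\ne0$ and each $F|_i$ has $r_i(F)$ distinct roots in $k$.

**Lemma 5.** If $F(a)\neq0$, then $F|_i$ has at most $r_i(F)$ distinct roots. If $a$ is transversal, then for every $i$:

1. $\deg g_\mu|_i=\deg_{x_i}g_\mu$ for all $\mu$;
2. the $g_\mu|_i$ are pairwise coprime;
3. $g_\mu|_i$ has simple roots if $\partial g_\mu/\partial x_i\ne0$.

Transversality passes to divisors of $F$. It holds for $F$ if it holds for all products $g_\mu g_\nu$.

*Proof.* By Gauss's lemma, each $g_\mu$ involving $x_i$ is irreducible over $K(x_l:l\ne i)$, and distinct ones have no common root. Hence $r_i(F)=\sum_\mu r_i(g_\mu)$.

Write $g_\mu=\tilde g_\mu(x_i^\theta)$, where $\tilde g_\mu$ is separable of degree $r_i(g_\mu)$ and $\theta$ is $1$ or a power of the characteristic. Then $g_\mu|_i$ has at most $r_i(g_\mu)$ distinct roots. Equality holds exactly when the specialization of $\tilde g_\mu$ has full degree and simple roots. So transversality means that equality holds for each $\mu$ and that the $g_\mu|_i$ are pairwise coprime. All the assertions follow. ∎

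For a nonzero bivariate polynomial, let $\Omega$ count its absolutely irreducible factors with multiplicity. Call $a$ **regular** for $F$ if it is transversal and, for all $i\ne j$, the number $\Omega(F|_{ij})$ equals $\Omega(F)$, where $F$ is viewed in $k(x_l:l\ne i,j)[x_i,x_j]$.

**Specialization.** Suppose $a$ is transversal, and translate it to the origin. Fix $i\ne j$. Write $x=x_i$ and $y=x_j$, and let $z$ denote the other variables. Let $E$ be an algebraic closure of $\operatorname{Frac}k[[z]]$.

The map $k[[z]]\to k$, $z\mapsto0$, extends to a homomorphism $V\to k$, where $V$ is a valuation ring of $E$ and the kernel is its maximal ideal [AM, 5.19–5.21]. We denote this map by a bar.

Factor $F=\kappa\prod_\nu w_\nu$ into irreducibles of $E[x,y]$, scaled so that $w_\nu\in V[x,y]$ and $\bar w_\nu\neq0$. By Gauss's lemma $\kappa$ is a unit of $V$, so $F|_{ij}=\bar\kappa\prod\bar w_\nu$. Degrees add and $\deg F|_i=\deg_xF$, and likewise for $y$. Therefore

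$$\deg\bar w_\nu(x,0)=\deg_xw_\nu,\qquad \deg\bar w_\nu(0,y)=\deg_yw_\nu.\tag{2}$$

In particular, no $\bar w_\nu$ is constant. Counting factors and using Lemma 5 gives the following.

**Lemma 6.** A transversal point is regular if and only if, for every pair $i\ne j$, all the $\bar w_\nu$ are irreducible over $k$. Hence regularity passes to divisors, and holds for $F$ if it holds for all $g_\mu g_\nu$. ∎

## 3. Irreducibility decouples

We need a formal version of the classical theorem, going back to Hurwitz, that separately rational functions are rational.

**Lemma 7.** Let $\gamma\in K[[y_1,\dots,y_r]]$ and $K_j=\operatorname{Frac}K[[y_l:l\ne j]]$. Suppose that for each $j$, the series $\gamma\in K_j[[y_j]]$ is a rational function of $y_j$ over some extension field of $K_j$. Then $\gamma\in K(y_1,\dots,y_r)$.

*Proof.* For fields $M\subseteq M'$ we have
$$M[[y]]\cap M'(y)\subseteq M(y).\tag{3}$$
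Indeed, once degree bounds are fixed, $Q\gamma=P$ is a homogeneous linear system over $M$ in the finitely many coefficients of $P$ and $Q$. A nonzero solution over $M'$ yields one over $M$, and every nonzero solution has $Q\ne0$.

Put $B_j=K[[y_{j+1},\dots,y_r]][y_1,\dots,y_j]$. We show by induction that $\gamma\in\operatorname{Frac}B_j$. The case $j=0$ is trivial.

Suppose $\gamma\in\operatorname{Frac}B_{j-1}$, and let $A=K[[y_{j+1},\dots,y_r]][y_1,\dots,y_{j-1}]\subseteq K_j$. Since $B_{j-1}\subseteq A[[y_j]]$, the coefficients of $\gamma$ as a series in $y_j$ lie in $M=\operatorname{Frac}A$. By hypothesis and (3), $\gamma\in M(y_j)=\operatorname{Frac}B_j$. ∎

Define a graph $\Gamma(F,a)$ as follows.

- Its vertices are the pairs $(i,u)$, where $u$ is a monic $K$-irreducible factor of $F|_i$.
- Vertices $(i,u)$ and $(j,v)$, possibly with $i=j$, are adjacent if the following holds. On some coordinate plane through $a$ containing both lines, the restriction of $F$ has a $K$-irreducible factor $w$ such that $u$ divides $w|_i$ and $v$ divides $w|_j$.

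Say that $(i,u)$ *belongs to* $g_\mu$ if $u$ divides $g_\mu|_i$.

**Theorem 8.**

(a) If $a$ is transversal, every vertex belongs to exactly one $g_\mu$, every $g_\mu$ has a vertex, and adjacent vertices belong to the same $g_\mu$.

(b) If $a$ is regular, the vertices belonging to each $g_\mu$ form one connected component.

*Proof.* Part (a) follows from Lemma 5, because each irreducible factor of $F|_{ij}$ divides some $g_\mu|_{ij}$.

For (b), take $a=0$ and fix $g=g_\mu$. Since $K$ is perfect, some partial derivative of $g$ is nonzero, say $\partial g/\partial x_1$. Let $Z\subset k$ be the set of roots of $g|_1$. By Lemma 5, they are simple and $|Z|=\deg_{x_1}g$. Hensel's lemma lifts each $\rho\in Z$ to a unique root $\alpha_\rho\in k[[x_2,\dots,x_n]]$ of $g$ with constant term $\rho$.

Let $C$ be a component containing a vertex $(1,u)$ of $g$. Let $Z_C\neq\emptyset$ consist of those $\rho\in Z$ whose minimal polynomial $u_\rho$ satisfies $(1,u_\rho)\in C$. Put
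$$G=\prod_{\rho\in Z_C}(x_1-\alpha_\rho).$$
The set $Z_C$ is stable under $\operatorname{Gal}(k/K)$. By uniqueness of the lifts, $G\in K[[x_2,\dots,x_n]][x_1]$.

*Step 1: $G$ is rational in each variable separately.* Fix $j\ge2$ and use the specialization of Section 2 with $x=x_1$ and $y=x_j$. Let $w_\nu$ now run over the irreducible factors of $g$ in $E[x,y]$. Over $E((y))$, the polynomial $g$ splits with the distinct roots $\alpha_\rho$. So the sets
$$Z_\nu=\{\rho\in Z:w_\nu(\alpha_\rho,y)=0\}$$
partition $Z$, and $|Z_\nu|=\deg_xw_\nu$. Setting $y=0$ and reducing gives $\bar w_\nu(\rho,0)=0$ for $\rho\in Z_\nu$.

By Lemma 6, $\bar w_\nu$ is irreducible over $k$. It therefore divides a single $K$-irreducible factor of $F|_{1j}$. Thus the vertices $(1,u_\rho)$ with $\rho\in Z_\nu$ are pairwise equal or adjacent, and $Z_C$ is a union of sets $Z_\nu$. Hence $G$ is a product of some of the $w_\nu$, each divided by its leading coefficient in $x$. So $G\in E(y)[x]$.

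*Step 2: $C$ contains every vertex $(1,u)$ of $g$.* By Step 1 and Lemma 7, $G\in K(x_2,\dots,x_n)[x_1]$. It shares a root with $g$, which is irreducible in this ring. Therefore $Z_C=Z$.

*Step 3: $C$ contains every vertex $(j,v)$ of $g$ with $j\ge2$.* In the notation of Step 1, a root of $v$ is a root of some $\bar w_\nu(0,y)$.

The coefficients of $g$ with respect to $x_1$ have no common factor in $K[x_2,\dots,x_n]$. Hence they have none in $K(z)[y]$, and none in $E[y]$. So $w_\nu\notin E[y]$, and we can pick $\rho\in Z_\nu$. The $K$-irreducible factor of $F|_{1j}$ divisible by $\bar w_\nu$ makes $(j,v)$ adjacent to $(1,u_\rho)\in C$. ∎

## 4. A short list containing a regular point

**Lemma 9.** There is a computable $c=c(d)$ with the following property. For every $f\in\mathcal S(n,s,d)$ there are at most $cn^2$ nonzero polynomials in $\mathcal S(n,(s+1)^c,cd)$ such that any point where none of them vanishes is regular for $f$. In characteristic $0$ one can take $c=O(d^2)$.

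*Proof.* Expand $f$ in one or two of its variables. The coefficients are polynomials in the other variables, and together they involve at most $s$ monomials. A nonzero polynomial expression of degree at most $c$ in these coefficients therefore lies in $\mathcal S(n,(s+1)^c,cd)$. Our list consists of $f$ and such expressions.

**Any characteristic.** Consider these statements, for $0\le r\le 2d$:

- a given univariate polynomial of degree at most $d$ is nonzero and has exactly $r$ distinct roots;
- a given bivariate polynomial of individual degree at most $d$ is nonzero and has $\Omega=r$.

Each is a first-order statement about the coefficients. The theory of algebraically closed fields has effective quantifier elimination, uniformly in the characteristic [Mar, §3.2]. So there is a finite set $\mathcal Q$ of integer polynomials in the coefficients, depending only on $d$, whose vanishing pattern decides all these statements.

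For every variable and every pair of variables, substitute the coefficients of $f$ into $\mathcal Q$. List the results that are not identically zero. At a point where nothing on the list vanishes, the specialized coefficients have the same vanishing pattern as the unspecialized ones. Such a point is regular.

**Characteristic $0$.** We use Sylvester ranks for lines, as in [BV, CS1], and the differential equation of Ruppert [Rup] (see also [Gao]) for planes.

For each $x_i$ occurring in $f$, list the leading coefficient in $x_i$ and a nonzero minor of maximal size of the Sylvester matrix of $f$ and $\partial f/\partial x_i$. Where these do not vanish, the degrees in $x_i$ of $f$ and of $\gcd(f,\partial f/\partial x_i)$ are preserved. Together with $f(a)\ne0$, this gives transversality.

For each pair $x=x_i$, $y=x_j$, consider the linear map
$$R_f(P,Q)=fP_y-Pf_y-fQ_x+Qf_x$$
on pairs of polynomials of degree at most $d$ in each of $x,y$. Its kernel consists of the pairs for which $(P\,dx+Q\,dy)/f$ is closed. Its matrix has $2(d+1)^2$ columns, and the entries are linear in the coefficients of $f$. List a nonzero minor of maximal size.

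Let $a$ be a point where nothing on the list vanishes. Use the specialization of Section 2; the translation does not affect ranks. Let $w$ be an irreducible factor of $f$ in $E[x,y]$, and let $u$ be an irreducible factor of $\bar w$ over $k$. By Lemma 6, it suffices to show that $u$ and $\bar w$ are proportional.

*Lifting.* The closed form $du/u$ gives a kernel vector of $R_{\bar f}$. The matrices $R_f$ and $R_{\bar f}$ have the same rank, so some minor of $R_f$ of that size is a unit of $V$. By Cramer's rule the kernel vector lifts. We get a closed form $\omega=(P\,dx+Q\,dy)/f$, with $P,Q\in V[x,y]$, that reduces to $du/u$.

*The shape of $\omega$.* We use the classical decomposition
$$\omega=\sum_\mu\lambda_\mu\frac{dW_\mu}{W_\mu}+dJ,\qquad\lambda_\mu\in E,\quad J\in E(x,y),\tag{4}$$
with distinct irreducible $W_\mu\in E[x,y]$.

To prove it, write $P/f=\partial_xJ_1+\sum_\alpha c_\alpha/(x-\alpha)$, where $J_1\in E(x,y)$ and $\alpha,c_\alpha$ are algebraic over $E(y)$. The function $\partial_y(P/f)=\partial_x(Q/f)$ has no residues in $x$, so $dc_\alpha/dy=0$. Thus $c_\alpha\in E$, and conjugate poles have equal residues. After subtracting $dJ_1$ and logarithmic terms, a closed form $B\,dy$ remains. Then $B\in E(y)$, and partial fractions in $y$ give (4).

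A pole of $J$ gives a pole of $dJ$ of order at least two, which logarithmic terms cannot cancel. So $J$ has poles only along $f=0$. We may take the $W_\mu$ to be all the distinct irreducible factors of $f$, scaled as in Section 2. Let $\lambda$ be the coefficient of $dw/w$ in (4).

*Residues.* By transversality, $\bar f(x,0)$ has $\sum_\mu\deg_xW_\mu$ distinct roots. With (2), this shows that the roots of $\prod_\mu W_\mu(x,0)$ are simple, lie in $V$, and have distinct reductions.

Let $\xi$ be a root of $w(x,0)$. Since $f(x,0)\neq0$, we can restrict (4) to $y=0$. The residue of $P(x,0)/f(x,0)$ at $\xi$ is therefore $\lambda$. Also $f(x,0)=(x-\xi)^ef_1(x)$, where $f_1\in V[x]$ and $f_1(\xi)$ is a unit. So this residue lies in $V$ and commutes with reduction. Hence
$$\operatorname{ord}_{\bar\xi}\,u(x,0)=\bar\lambda .$$
The same holds, with the same $\lambda$, at the roots of $w(0,y)$.

By (2), $\bar w$ has full degree on both axes, and hence so does $u$. So $u$ vanishes at one of the points just considered, and $\bar\lambda\ne0$. Then $u$ vanishes at all of them. These are $\deg_xw$ points on one axis and $\deg_yw$ on the other. Thus $u$ has the same degrees as $\bar w$, and the two are proportional. ∎

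The next lemma is the construction of Klivans and Spielman [KS].

**Lemma 10.** Over a field with sufficiently many (polynomially many) elements, one can construct a list of $\mathrm{poly}(n,N,\sigma,\delta)$ points such that any $N$ members of $\mathcal S(n,\sigma,\delta)$ are simultaneously nonzero at one of them.

*Proof.* Take the least prime $\pi>\max(\delta,nN\sigma)$. For $0\le b<\pi$, substitute $x_i=t^{\,b^{i-1}\bmod\pi}$. Two distinct monomials collide for fewer than $n$ values of $b$. Fix one monomial in each of the $N$ polynomials. For some $b$, none of these collides with another monomial of its own polynomial.

For that $b$, the product of the substituted polynomials is nonzero and has degree at most $Nn\delta\pi$. Now try every $b$ and $Nn\delta\pi+1$ values of $t$. ∎

## 5. The algorithm

We use three standard deterministic polynomial-time routines:

- factorization of dense univariate and bivariate polynomials over $\mathbb Q$ [Kal] and over $\mathbb F_q$ [Len];
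- construction of extensions of finite fields [Sho];
- interpolation of a member of $\mathcal S(n,T,d)$ from a black box, in time $\mathrm{poly}(n,T,d)$ [KS].

Over $\mathbb F_q$, first pass to a large enough extension of prime degree $\ell>d$. This does not change the factorization. An irreducible polynomial of individual degree at most $d$ has at most $d$ absolutely irreducible factors. Frobenius permutes them cyclically, and its $\ell$-th power is still transitive.

### Proof of Theorem 2

Write $F=\kappa\prod_{\mu=1}^m g_\mu^{e_\mu}$, where $m\le D$ and $g_\mu$ divides $f_\mu\in\mathcal S(n,s,d)$. Apply Lemma 9 to the at most $D^2$ products $f_\mu f_\nu\in\mathcal S(n,s^2,2d)$. By Lemmas 10 and 6, we can construct a list of $\mathrm{poly}(n,D,s^{c(d)})$ points containing a regular point for $F$. The list depends only on the parameters, so the $f_\mu$ need not be known.

**Step 1: identify the factors.** For each listed $a$ with $F(a)\ne0$, interpolate and factor all $F|_i$ and $F|_{ij}$. Keep the points that maximize the total number of distinct roots of $F|_1,\dots,F|_n$. By Lemma 5, these are exactly the transversal points on the list.

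Among them, choose $a$ for which $\Gamma(F,a)$ has the fewest components. By Theorem 8, each of these graphs has at least $m$ components, and one has exactly $m$. So at the chosen point, the components are exactly the vertex sets of $g_1,\dots,g_m$.

**Step 2: find the multiplicities.** Fix a component $C$, with factor $g$ of multiplicity $e$. Let $e_{i,u}$ be the multiplicity of $u$ in $F|_i$. By Lemma 5, for $(i,u)\in C$ this is $e$ times the multiplicity of $u$ in $g|_i$. The latter is $1$ when $\partial g/\partial x_i\neq0$, which holds for some $i$. Hence
$$e=\min_{(i,u)\in C}e_{i,u}.$$
Moreover,
$$U_i=\prod_{u:\,(i,u)\in C}u^{e_{i,u}}$$
is the monic scalar multiple of $(g|_i)^e$, and it is coprime to $F|_i/U_i$.

**Step 3: evaluate $g$ by decoupling.** We combine (1) with Hensel lifting along a line, a device of Kaltofen and Trager [KT]. Given a point $b$, put $\xi(t)=a+t(b-a)$. For each $i$, interpolate
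$$A_i(t,X)=F(\xi_1(t),\dots,\xi_{i-1}(t),X,a_{i+1},\dots,a_n).$$
We have $A_i(0,X)=F|_i$, which has full degree. So the leading coefficient of $A_i$ in $X$ is a unit of $K[[t]]$. By Hensel's lemma, $A_i$ has a unique monic factor $\hat U_i\in K[[t]][X]$ that reduces to $U_i$ modulo $t$.

By uniqueness, $\hat U_i$ equals $g(\xi_1,\dots,\xi_{i-1},X,a_{i+1},\dots,a_n)^e$ divided by its leading coefficient in $X$. This unknown coefficient cancels in the $i$-th ratio of (1), so
$$\left(\frac{g(\xi(t))}{g(a)}\right)^{e}=\prod_{i=1}^n\frac{\hat U_i(t,\xi_i(t))}{\hat U_i(t,a_i)}.\tag{5}$$
The denominators are units, because $U_i(a_i)\ne0$. The left side is a polynomial of degree at most $D$, so it suffices to compute modulo $t^{D+1}$.

Now take the unique $e$-th root with constant term $1$. If the characteristic does not divide $e$, use the binomial series, whose coefficients lie in $\mathbb Z[1/e]$. Otherwise use it for the part of $e$ prime to $p$, and take the remaining $p$-th roots termwise. Setting $t=1$ gives $g(b)/g(a)$.

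Each step uses polynomially many field operations. Over $\mathbb Q$, the listed points and the interpolated polynomials have polynomial bit length. So do their factors, by the classical height bound [Mah], and hence so do the truncated series in (5). ∎

### Proof of Theorem 1

**Circuits.** Apply the algorithm to $F=f$. Suppose first that the characteristic does not divide $e$. All data at $t=0$, including the Bézout identities for Hensel lifting, are independent of $b$. So Step 3 has no branching and divides only by precomputed nonzero constants. It is an arithmetic circuit of polynomial size for $g/g(a)$.

In characteristic $p$, we reduce to that case. Write
$$f=\sum_{r\in\{0,\dots,p-1\}^n}x^rf_r^{\,p},$$
and call the nonzero $f_r$ the *children* of $f$. They have at most $s$ terms in total and individual degree at most $d/p$. So $f$ has at most $s\log_2 d$ nonconstant descendants, all in $\mathcal S(n,s,d)$.

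Suppose $f=g^{pe'}h$ with $g\nmid h$. Then $f_r=g^{e'}h_r$, and some $h_r$ is not divisible by $g$. By iteration, every irreducible factor $g$ of $f$ has positive multiplicity prime to $p$ in $f$ or in a descendant.

Run Step 1 on the product of $f$ and its nonconstant descendants. The chosen point is transversal for each of these polynomials. So the formula in Step 2 gives the multiplicity, possibly zero, of each irreducible factor in each of them. For every $g$ dividing $f$, apply Step 3 to a polynomial in which its multiplicity is prime to $p$.

**Listing terms.** Normalize $g(a)=1$. For $T=2,4,8,\dots$, run sparse interpolation on $g$ with bound $T$, stopping it at its time limit. Discard the result unless it is some $g'\in\mathcal S(n,T,d)$. It remains to test whether $g'=g$.

Since $fg'\in\mathcal S(n,sT,2d)$, Lemmas 9 and 10 give a list containing a point $a'$ that is transversal for $gg'$. Accept if $g$ and $g'$ agree on every axis-parallel line through every listed point. This takes $d+1$ evaluations per line.

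Suppose the test accepts. By Lemma 5, the restrictions at $a'$ determine the multiplicity, in $g$ and in $g'$, of each irreducible factor of $gg'$. So $g$ and $g'$ are proportional. They are equal because $g(a')=g'(a')\neq0$. Conversely, the test accepts once $T$ is at least the number of terms of $g$. ∎

## 6. The size of the factors

The proof of Theorem 3 also proceeds one variable at a time from a normalized reference coefficient. Only $\log_2s$ variables are needed.

An *extreme coefficient* of a polynomial in a variable is its highest or lowest nonzero coefficient in that variable. For nonzero $\varphi\in\mathbb C[y_1,\dots,y_r]$, let
$$M(\varphi)=\exp\int_{|y_1|=\dots=|y_r|=1}\log|\varphi|$$
be its Mahler measure, where the integral is against Haar probability measure. Put $M(0)=0$. We use these standard facts [Mah].

- **(M1)** $M$ is multiplicative, and $M(\varphi)\le\|\varphi\|_2$.
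- **(M2)** $M(\varphi)\ge M(\varphi^*)$ for every extreme coefficient $\varphi^*$ of $\varphi$. This follows from Jensen's formula.
- **(M3)** If $\varphi$ has individual degree at most $d$, the coefficient of $y^u$ has modulus at most $\prod_i\binom d{u_i}M(\varphi)$. Hence $\|\varphi\|_2\le2^{dr}M(\varphi)$.

### Proof of Theorem 3

Write $f=gh$. We start with a halving argument, used for other purposes in [BV, BKRS]. If $f$ has at least two terms, choose a variable in which two of them differ. One of the two extreme coefficients in this variable has at most half of the terms. Pass to it and repeat. After $r\le\log_2s$ steps, a single term remains. Let $y$ denote the $r$ chosen variables and $z$ the others.

Taking the highest coefficient is multiplicative, and so is taking the lowest. So the same steps turn $h$ into a divisor of a single term, that is, into some $\eta z^v$ with $\eta\ne0$.

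Fix a value $\zeta$ of $z$ with all coordinates of modulus $1$. Since $\eta\zeta^v\neq0$, none of the successive extreme coefficients of $h$ vanishes identically at $z=\zeta$. They therefore specialize to successive extreme coefficients of $h(y,\zeta)$. By (M2),
$$M(h(\cdot,\zeta))\ge|\eta|\qquad\text{for every such }\zeta.$$
By (M3) and (M1),
$$|\eta|\,\|g(\cdot,\zeta)\|_2\le2^{dr}M(g(\cdot,\zeta))\,M(h(\cdot,\zeta))\le s^d\|f(\cdot,\zeta)\|_2.$$
Square this and integrate over $\zeta$. Parseval's identity gives
$$|\eta|\,\|g\|_2\le s^d\|f\|_2.\tag{6}$$
If $g$ and $h$ have integer coefficients, then $|\eta|\ge1$. This proves the norm bound.

For the bound on the number of terms, rescale $g$ and $h$ so that their coefficients lie in a number field $L$ and $\eta=1$. This is possible because polynomials irreducible over $\overline{\mathbb Q}$ remain irreducible over $\mathbb C$.

Let $I(\cdot)$ denote the fractional ideal generated by the coefficients. Gauss's lemma gives $I(g)I(h)=I(f)$. Since $1\in I(h)$, we get $I(g)\subseteq I(f)$. So the coefficients of $g$ are algebraic integers.

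For a nonzero algebraic integer $\gamma\in L$, the average of $|\sigma\gamma|^2$ over the embeddings $\sigma:L\to\mathbb C$ is at least $|N_{L/\mathbb Q}\gamma|^{2/[L:\mathbb Q]}\ge1$. Applying (6) to each factorization $\sigma f=\sigma g\cdot\sigma h$, we obtain
$$\#\{\text{terms of }g\}\le\operatorname{avg}_\sigma\|\sigma g\|_2^2\le s^{2d}\operatorname{avg}_\sigma\|\sigma f\|_2^2\le s^{2d+1}H^2.\qquad∎$$

The exponent of $s$ must depend on $d$. The polynomial $\prod_{i=1}^r(x_i^{d+1}-1)$ has $s=2^r$ terms and a divisor of individual degree $d$ with $s^{\log_2(d+1)}$ terms.

### Proof of Corollary 4

Compute the circuits of Theorem 1. Apply sparse interpolation to each, with the bound $T=s^{2d+1}H^2$ from Theorem 3. ∎
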